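\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
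\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\vol}{vol}

\title{Non-extendable orders on Kazhdan lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in a noncompact connected semisimple Lie group with finite center and property (T). We show that a left-invariant partial order on $\Gamma$ never extends to an invariant random total order if its positive elements generate a subgroup of finite index. Glasner, Lin and Meyerovitch proved this for one particular order on $\SL_3(\Z)$. We deduce it from a structure theorem: every ergodic invariant random order on $\Gamma$ refines the order given by an equivariant family of uniformly distributed real labels. The same holds for groups satisfying the spectral criterion for property (T). In particular, lattices in $\Sp(n,1)$, $n\ge2$, and in $F_4^{-20}$ are not left-orderable, and neither are cocompact lattices of $\widetilde A_2$-buildings.
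\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Deciding which groups can be ordered is a classical problem, and for lattices in Lie groups it is closely tied to rigidity. Witte Morris showed that finite index subgroups of $\SL_n(\Z)$, $n\ge3$, have no left-invariant total order \cite{Wit94}. Deroin and Hurtado extended this to all irreducible lattices in connected semisimple Lie groups with finite center and real rank at least two \cite{DH}; see \cite{Wit24} for an exposition and for the $p$-adic case. Their paper leaves open the rank one lattices with Kazhdan's property (T), namely those in $\Sp(n,1)$, $n\geq 2$, and in $F_4^{-20}$.

This paper concerns \emph{invariant random orders}, that is, random total orders on a group whose law is preserved by left multiplication. Every countable group has one, so the question becomes which left-invariant partial orders can be extended to one. On an amenable group all of them can \cite{AMR}. Glasner, Lin and Meyerovitch found the first that cannot: the order on $\SL_3(\Z)$ generated by the six elementary matrices $I+E_{ij}$ \cite[Section 3]{GLM}. Their proof adapts that of Witte Morris. It uses the commutation relations among these matrices and needs all six to be positive. Alpeev \cite{Alp} lifted the example to the free group $F_2$, and hence to every group containing $F_2$. He deduced that every non-amenable group has a non-extendable \emph{random} partial order.

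These results exhibit particular orders, all derived from the one on $\SL_3(\Z)$. We prove that on a lattice in a Kazhdan semisimple Lie group, \emph{every} left-invariant partial order whose positive elements generate a finite index subgroup is non-extendable. This is new already for $\SL_3(\Z)$. It also applies to cocompact lattices and to rank one, where it settles the case left open in \cite{DH}.

The paper is organized as follows. In Section~\ref{sec:def} we fix notation, introduce rank functions of random orders, and show that they obstruct extension. In Section~\ref{sec:lattices} we prove that every ergodic invariant random order on a Kazhdan lattice has a rank function (Theorem~\ref{thm:rank}). This gives the main result, Theorem~\ref{thm:main}, in a quantitative form. We also show that its conclusion characterizes property (T) among semisimple Lie groups. In Section~\ref{sec:complexes} we prove the same theorems for groups acting on $2$-complexes whose links have spectral gap greater than $1/2$. The last section contains two questions.

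\begin{remark}
For lattices with property (T), our argument gives a short proof of the Deroin--Hurtado theorem that does not rely on \cite{DH}. It does not cover irreducible lattices without property (T), such as $\SL_2(\Z[\sqrt2])$, whose non-orderability is also proved there.
\end{remark}

\begin{remark}
We adapt the vanishing arguments of Matsushima \cite{Mat}, in the form given by Mok, Siu and Yeung \cite{MSY}, and of Garland \cite{Gar}. These were used to prove property (T) in \cite{BS,Pan,Zuk}. Studying orders through harmonic functions goes back to \cite{DKNP,DH}. The new point is that the formulas of Matsushima and Garland hold for a trilinear form attached to a random order, although no invariant inner product is available. The error terms cancel because exactly one of three distinct points is the largest. A related three-point identity underlies the Hilbert transforms on left-orderable groups of \cite{GPX}.
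\end{remark}

\section{Definitions, and basic observations}\label{sec:def}

\subsubsection*{Orders and cones.}
Let $\Gamma$ be a countably infinite group, and let $\Ord(\Gamma)$ be the compact space of strict total orders on it. The group acts on this space by
\[
x\,(\gamma\cdot{\prec})\,y\iff \gamma^{-1}x\prec\gamma^{-1}y .
\]
An \emph{invariant random order}, or IRO, is an invariant Borel probability measure on $\Ord(\Gamma)$. We write $\Pr$ and $\E$ for probability and expectation.

A \emph{cone} is a subsemigroup $P\subset\Gamma$ with $e\notin P$, and $\langle P\rangle$ denotes the subgroup it generates. Cones correspond to left-invariant partial orders, with $x$ below $y$ when $x^{-1}y\in P$. We call $P$ \emph{extendable} if some IRO almost surely extends this partial order. By invariance this means that $\Pr(e\prec s)=1$ for all $s\in P$. By ergodic decomposition the IRO can then be taken ergodic.

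\begin{prop}\label{prop:line}
If $\Gamma$ acts nontrivially on $\R$ by increasing homeomorphisms, then it has an extendable cone $P$ with $\langle P\rangle=\Gamma$.
\end{prop}

\begin{proof}
Choose $t\in\R$ not fixed by $\Gamma$, and let $P=\{\gamma:\gamma t>t\}$. This is a nonempty cone. If $\gamma t\neq t$, then $\gamma$ or $\gamma^{-1}$ lies in $P$. If $\gamma t=t$, then $\gamma=p^{-1}(p\gamma)$ with $p,p\gamma\in P$. So $P$ generates $\Gamma$. Order the elements $\gamma$ by the value of $\gamma t$, and break ties using independent uniform random variables indexed by $\Gamma$. The result is an IRO extending $P$.
\end{proof}

\subsubsection*{Rank functions.}

\begin{definition}
A \emph{rank function} for an ergodic IRO $\mu$ is a Borel map $\rho:\Ord(\Gamma)\to[0,1]$ such that $\rho_*\mu$ is Lebesgue measure and the labels $u(\gamma)=\rho(\gamma^{-1}\cdot{\prec})$ almost surely satisfy
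\[
x\prec y\ \Longrightarrow\ u(x)\le u(y).
\]
\end{definition}

If $\Gamma$ has property (T), then it is finitely generated and every finite generating set $S$ has a \emph{Kazhdan constant} $\kappa>0$. This means that $\max_{s\in S}\|sv-v\|\ge\kappa\|v\|$ for all vectors $v$ in all unitary representations without nonzero invariant vectors. We do not assume that $S$ is symmetric.

\begin{prop}\label{prop:obstruction}
Suppose that every ergodic IRO on $\Gamma$ has a rank function.
\begin{enumerate}
\item If $P$ is an extendable cone, then $\langle P\rangle$ has infinite index.
\item If $S$ is a finite generating set with Kazhdan constant $\kappa$, then every IRO satisfies $\sum_{s\in S}\Pr(s\prec e)\ge\kappa^2/24$.
\end{enumerate}
\end{prop}

\begin{proof}
In both parts we may assume that the IRO is ergodic. Let $\rho$ be its rank function.

(1) For $s\in P$ we have $u(e)\le u(s)$ almost surely. The two variables have the same law, so they are almost surely equal. Hence $\rho$ is $\langle P\rangle$-invariant, and $\{\rho\le t\}$ is a $\langle P\rangle$-invariant set of measure $t$. By ergodicity its $\Gamma$-translates cover almost everything when $t>0$. Thus $t\,[\Gamma:\langle P\rangle]\ge1$ for all $t\in(0,1]$.

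(2) The function $\rho-\frac12$ has mean zero and squared $L^2$-norm $\frac1{12}$. So for some $s\in S$ the variable $W=u(e)-u(s)$ satisfies $\E W^2\ge\kappa^2/12$. Since $|W|\le1$ and $\E W=0$,
\[
\E W^2\le\E|W|=2\,\E W^+\le2\Pr(s\prec e).\qedhere
\]
\end{proof}

We will obtain rank functions as limits of approximate ones.

\begin{lemma}\label{lem:limit}
Let $\Gamma$ have property (T) and let $\mu$ be an ergodic IRO. Suppose that $\eta_n$ are ergodic invariant probability measures on the space $\Ord(\Gamma)\times[0,1]^\Gamma$ of pairs $(\prec,u)$, with first marginal $\mu$, such that:
\begin{enumerate}
\item[(a)] the law of $u(e)$ under $\eta_n$ converges to Lebesgue measure;
\item[(b)] $\int(u(e)-u(\gamma))^+\,1_{\{e\prec\gamma\}}\,d\eta_n\to0$ for every $\gamma\in\Gamma$.
\end{enumerate}
Then $\mu$ has a rank function.
\end{lemma}

\begin{proof}
Let $\eta$ be a weak-$*$ limit point of $(\eta_n)$. For an action of a Kazhdan group on a compact metrizable space, the ergodic measures form a closed set \cite[Theorem 1]{GW}. So $\eta$ is ergodic. Under $\eta$ the label $u(e)$ is uniform. The integrand in (b) is continuous, so by invariance $x\prec y$ implies $u(x)\le u(y)$ almost surely.

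It remains to recover $u$ from $\prec$, which we do as in the proof of \cite[Theorem 5.3]{GLM}. Let $\nu$ be a symmetric probability measure of full support on $\Gamma$. By the mean ergodic theorem, $\nu^{*n}\{\gamma:u(\gamma)\le t\}\to t$ in $L^2(\eta)$ for each $t\in[0,1]$. Along a subsequence this holds almost surely for all rational $t$. By monotonicity it then holds for all $t$ simultaneously, and also with $<$ in place of $\le$. Since
\[
\{\gamma:u(\gamma)<u(e)\}\subset\{\gamma:\gamma\prec e\}\subset\{\gamma:u(\gamma)\le u(e)\},
\]
we get $\nu^{*n}\{\gamma:\gamma\prec e\}\to u(e)$ almost surely along the subsequence. Thus $u(e)=\rho(\prec)$ almost surely for a Borel function $\rho$. By invariance $u(\gamma)=\rho(\gamma^{-1}\cdot{\prec})$.
\end{proof}

\subsubsection*{Distribution functions.}
Give $\Omega=\Gamma\times[0,1]$ the product of counting measure and Lebesgue measure. An order on $\Gamma$ extends lexicographically to $\Omega$: we put $(\gamma,t)\prec(\gamma',t')$ if $\gamma\prec\gamma'$, or if $\gamma=\gamma'$ and $t<t'$. For a real function $h\in L^1(\Omega)$ let
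\[
F_h(w)=\int_{x\prec w}h(x)\,dx .
\]
This function is continuous on each $\{\gamma\}\times[0,1]$, so $\sup|F_h|$ is a supremum over a fixed countable set and is measurable in $(\prec,h)$. If $h$ is a probability density, then $F_h$ is nondecreasing with values in $[0,1]$.

\begin{lemma}\label{lem:sum}
For $h,h_1,\dots,h_n\in L^1(\Omega)$ and $w\in\Omega$,
\begin{align}
\sum_{i=1}^n\int h_i\prod_{j\ne i}F_{h_j}&=\prod_{i=1}^n\int h_i, \label{eq:sum}\\
F_h(w)^n&=n\int_{z\prec w}F_h(z)^{n-1}h(z)\,dz. \label{eq:power}
\end{align}
\end{lemma}

\begin{proof}
Almost every point of $\Omega^n$ has distinct coordinates. For \eqref{eq:sum}, split the integral of $h_1(x_1)\cdots h_n(x_n)$ according to which coordinate is largest. For \eqref{eq:power}, do the same on $\{x:x\prec w\}^n$ with all $h_i=h$.
\end{proof}

\section{Non-extendable partial invariant orders on lattices}\label{sec:lattices}

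Let $G$ be a noncompact connected semisimple Lie group with finite center and property (T). The last condition says that no simple ideal of its Lie algebra $\fg$ is isomorphic to $\mathfrak{so}(n,1)$ or $\mathfrak{su}(n,1)$ \cite[Section 3.5]{BHV}. Let $\Gamma<G$ be any lattice. It is infinite and has property (T). The main result is the following.

\begin{thm}\label{thm:main}
If the positive elements of a left-invariant partial order on $\Gamma$ generate a subgroup of finite index, then no invariant random total order extends it. Moreover, if $S$ is a finite generating set of $\Gamma$ with Kazhdan constant $\kappa$, then every IRO on $\Gamma$ satisfies
\[
\sum_{s\in S}\Pr(s\prec e)\ge\frac{\kappa^2}{24}.
\]
\end{thm}

By Proposition~\ref{prop:obstruction}, this follows from a statement about all IROs.

\begin{thm}\label{thm:rank}
Every ergodic IRO on $\Gamma$ has a rank function.
\end{thm}

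A nontrivial countable left-orderable group acts faithfully on $\R$ by increasing homeomorphisms. So Theorem~\ref{thm:main} and Proposition~\ref{prop:line} give:

\begin{cor}\label{cor:line}
Every action of $\Gamma$ on $\R$ by increasing homeomorphisms is trivial. In particular, no lattice in $\Sp(n,1)$, $n\ge2$, or in $F_4^{-20}$ is left-orderable.
\end{cor}

\begin{example}
The matrices $I+E_{12}$, $I+E_{23}$, $I+E_{31}$ generate the group $\SL_3(\Z)$. So these three already generate a non-extendable cone, properly contained in the cone of \cite{GLM}. Likewise, for $n\ge3$ and $N\geq 1$, the cone of matrices in $\SL_n(\Z)$ with all entries greater than $N$ is non-extendable. Indeed, it is nonempty and stable under multiplication by each $I+E_{ij}$, so it generates $\SL_n(\Z)$.
\end{example}

\begin{example}
Let $G$ be $\Sp(n,1)$ or $F_4^{-20}$, and let $O$ be a small open ball in the sphere at infinity. Then $P=\{\gamma\in\Gamma:\gamma\overline O\subset O\}$ is a cone. Given $\gamma\in\Gamma$, choose loxodromic elements $p,q\in\Gamma$ with attracting points $p^+,q^+\in O$ and repelling points $p^-,q^-\notin\overline O$, such that $q^-\ne\gamma p^+$. For large $k$, the elements $p^k$, $q^k$ and $q^k\gamma p^k$ all lie in $P$. Hence $P$ generates $\Gamma$ and is non-extendable.
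\end{example}

\begin{remark}
Neither hypothesis of Theorem~\ref{thm:main} can be dropped. A cone contained in an amenable subgroup is always extendable \cite[Section 2]{GLM}. Next, suppose that a connected semisimple group with finite center does not have property (T). Its adjoint group then has a direct factor of type $\mathfrak{so}(n,1)$ or $\mathfrak{su}(n,1)$, and this factor has a lattice mapping onto $\Z$ \cite{Mil,Kaz}. Multiply it by a lattice in the remaining factors and pull back. By Proposition~\ref{prop:line}, the resulting lattice has an extendable generating cone.
\end{remark}

Before proving Theorem~\ref{thm:rank}, let us explain the plan. We spread a probability measure around a point $x$ by running Brownian motion for a long time, and use the mass lying below $x$ as the label of $x$. A Poincar\'e inequality, Proposition~\ref{prop:poincare}, forces these labels to be nearly monotone and nearly uniform. Its proof needs one fact from Lie theory, which we establish first.

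\subsubsection*{The isotropy representation.}
Fix a Cartan decomposition $\fg=\fk\oplus\fp$ with maximal compact subgroup $K$, so that $G=\exp(\fp)K$. Let $X_1,\dots,X_d$ be an orthonormal basis of $\fp$ for the Killing form $B$. Identify $\mathfrak{so}(\fp)$ with the skew-symmetric $d\times d$ matrices, with norm $|b|^2=-\frac12\tr b^2$. Let $\fh\subset\mathfrak{so}(\fp)$ be the image of $\fk$ under $\ad$. We use standard structure theory, as in \cite{Kna}.

\begin{lemma}\label{lem:ranktwo}
The algebra $\fh$ contains no matrix of rank two.
\end{lemma}

\begin{proof}
The algebra $\fh$ is block diagonal with respect to the simple ideals of $\fg$, and skew matrices have even rank. So we may assume that $\fg$ is simple. Suppose there are $Z\in\fk$ and orthonormal $e_1,e_2\in\fp$ with
\[
[Z,Y]=B(Y,e_1)e_2-B(Y,e_2)e_1\qquad(Y\in\fp).
\]
Let $\fa\subset\fp$ be a maximal abelian subspace containing $e_1$, and let $\fa_0=\fa\cap e_1^\perp$. Invariance of $B$ gives $[Z,\fa]\perp\fa$, so $e_2=[Z,e_1]\perp\fa$. Therefore $Z$ centralizes $\fa_0$, and by the Jacobi identity so does $e_2$.

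Let $\beta$ be a restricted root with $\beta(H)\ne0$ for some $H\in\fa_0$. Take $0\ne Y\in\fp\cap(\fg_\beta+\fg_{-\beta})$. The symmetric operator $(\ad H)^2$ on $\fp$ kills $e_1,e_2$ and multiplies $Y$ by $\beta(H)^2$. Hence $Y\perp e_1,e_2$, and $[Z,Y]=0$. So $Z$ commutes with $[[H,Y],Y]$, which is a nonzero multiple of the vector in $\fa$ dual to $\beta$. This forces $\beta(e_1)=0$. Thus every root vanishes on $\fa_0$ or on $e_1$. The restricted root system is irreducible, so $\fa_0=0$ and $\fg$ has real rank one.

By property (T), $\fg$ is $\mathfrak{sp}(n,1)$ with $n\ge2$, or $\mathfrak f_4^{-20}$. Conjugate $Z$ into a maximal torus of $\fk$. The weights of $\fp\otimes\mathbf C$ are, respectively,
\[
\pm t_0\pm t_j\quad(1\le j\le n)\qquad\text{and}\qquad\tfrac12(\pm t_1\pm t_2\pm t_3\pm t_4).
\]
In both cases each weight $\lambda$ is a linear combination of the weights other than $\pm\lambda$. But a rank two element is annihilated by all weights except for one pair $\pm\lambda$, a contradiction.
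\end{proof}

\begin{lemma}\label{lem:theta}
There is $\theta<1$ such that, for an orthonormal basis $(A_r)$ of $\fh$ and every real symmetric matrix $\xi$,
\[
\sum_r\tr(A_r\xi A_r\xi)\le\theta\tr\xi^2 .
\]
\end{lemma}

\begin{proof}
Let $\ft$ be a maximal abelian subalgebra of $\fh$, and regard the weights of $V=\fp\otimes\mathbf C$ as real functionals on $\ft$. Let $\theta$ be the maximum of $|\lambda|^2$ over these weights. If $H\in\ft$ has rotation angles $\alpha_j$, then $|H|^2=\sum\alpha_j^2$, and each $\lambda(H)$ is $0$ or some $\pm\alpha_j$. So $\theta\le1$, with equality only if $\ft$ contains a matrix of rank two. By Lemma~\ref{lem:ranktwo}, $\theta<1$.

Choose positive roots for $(\fh,\ft)$, with half-sum $\delta$. The Casimir element $-\sum A_r^2$ acts on an irreducible module $V_\sigma$ of highest weight $\sigma$ by $c(\sigma)=\langle\sigma,\sigma+2\delta\rangle$. If $V_\sigma$ occurs in $V_\lambda\otimes V_{\lambda'}$, then $\lambda+\lambda'-\sigma$ is a sum of positive roots, so $c(\sigma)\le c(\lambda+\lambda')$. On $V_\lambda\otimes V_{\lambda'}$, the eigenvalues of the Hermitian operator $-\sum A_r\otimes A_r$ are therefore at most
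\[
\tfrac12\big(c(\lambda+\lambda')-c(\lambda)-c(\lambda')\big)=\langle\lambda,\lambda'\rangle .
\]
Decomposing $V$ into irreducibles gives $-\sum A_r\otimes A_r\le\theta$ on $V\otimes V$. When tensors are written as matrices, this operator is $\xi\mapsto\sum A_r\xi A_r$.
\end{proof}

\subsubsection*{The induced random order.}
Fix an ergodic IRO $\mu$ on $\Gamma$. Choose a Borel set $D$ with $G=\bigsqcup_\gamma\gamma D$, and normalize Haar measure so that $\vol D=1$. A measure preserving Borel bijection $D\to[0,1]$ identifies $G$ with $\Omega$. In this way each order $\prec$ on $\Gamma$ extends to $G$, equivariantly under $\Gamma$.

Let $\omega=(\prec,g)$, where $\prec$ has law $\mu$ and $g$ is independent and uniform in $D$. Define an order on $G$ by
\[
x<_\omega y\iff gx\prec gy .
\]
This random order is $G$-invariant. Indeed, given $a\in G$, write $ga=\gamma g'$ with $\gamma\in\Gamma$ and $g'\in D$. Then $\omega\mapsto\omega'=(\gamma^{-1}\cdot{\prec},g')$ preserves the measure, and $ax<_\omega ay$ if and only if $x<_{\omega'}y$.

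For the rest of this section $F_h$ is computed with respect to $<_\omega$, and Lemma~\ref{lem:sum} still applies. For real functions in $L^1(G)$ put
\[
M(h_1,\dots,h_k;h)=\E\int_G F_{h_1}\cdots F_{h_k}\,h,\qquad N(h)=\E\sup|F_h| .
\]
Then $M$ is a bounded multilinear form, symmetric in $h_1,\dots,h_k$, and $N$ is a seminorm bounded by the $L^1$-norm. Both are invariant under the left regular representation $(ah)(x)=h(a^{-1}x)$.

Write $Xh$ for the derived action of $X\in\fg$ on smooth vectors of $L^1(G)$. Note that $\int Xh=0$. Differentiating the invariance of $M$ gives
\begin{equation}\label{eq:leibniz}
\sum_{i=1}^kM(h_1,\dots,Xh_i,\dots,h_k;h)+M(h_1,\dots,h_k;Xh)=0 .
\end{equation}

Let $m$ be a left $K$-invariant probability density that is a smooth vector of $L^1(G)$. Put
\[
m_i=X_im,\qquad m_{ij}=X_iX_jm,\qquad\Delta m=\sum_i m_{ii},\qquad\En(m)=\sum_iM(m_i,m_i;m).
\]
Since $[\fp,\fp]\subset\fk$ annihilates $m$, we have $m_{ij}=m_{ji}$. The next lemma is the key cancellation.

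\begin{lemma}\label{lem:cancel}
For every skew-symmetric matrix $b$,
\[
\sum_{i,j,k,l}b_{ij}b_{kl}\,M(m_k,m_{jl};m_i)=0 .
\]
\end{lemma}

\begin{proof}
Write $\sum'$ for summation against $b_{ij}b_{kl}$. Call the sum in the statement $I$, and let $J=\sum'M(m_i,m_k;m_{jl})$. Exchanging the pairs $(i,j)$ and $(k,l)$ shows that
\begin{equation}\label{eq:swap}
I={\sum}'M(m_i,m_{jl};m_k).
\end{equation}
Apply \eqref{eq:sum} to $m_i,m_k,m_{jl}$, whose integrals vanish, and sum. This gives $2I+J=0$.

On the other hand, \eqref{eq:leibniz} with $X=X_j$ gives
\[
M(m_{ji},m_k;m_l)+M(m_i,m_{jk};m_l)+M(m_i,m_k;m_{jl})=0 .
\]
Apply $\sum'$. The first term contributes $0$, because $m_{ji}$ is symmetric and $b_{ij}$ is skew. The second contributes $-I$, by \eqref{eq:swap} after exchanging $k$ and $l$. The third contributes $J$. So $J=I$, and $3I=0$.
\end{proof}

\begin{prop}\label{prop:poincare}
For every $m$ as above,
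\[
\En(m)\le\frac{2\theta}{1-\theta}\,M(\Delta m,\Delta m;m).
\]
\end{prop}

\begin{proof}
Let $\xi=\xi(\omega,z)$ be the symmetric matrix with entries $F_{m_{ij}}(z)$. Let $\E_m$ denote expectation over $\omega$ and over an independent point $z$ with density $m$. Then
\[
L:=M(\Delta m,\Delta m;m)=\E_m(\tr\xi)^2 .
\]
For a skew matrix $b$, let $Z_b=\frac12\sum b_{ij}[X_i,X_j]\in\fk$. Since $Z_bm=0$, we have
\[
\sum_{i,j}b_{ij}X_im_{jl}=Z_bX_lm=[Z_b,X_l]m .
\]
By \eqref{eq:leibniz},
\[
M(m_{ik},m_{jl};m)+M(m_k,X_im_{jl};m)+M(m_k,m_{jl};m_i)=0 .
\]
Sum this against $b_{ij}b_{kl}$. The last term disappears by Lemma~\ref{lem:cancel}. Also $\sum b_{ij}b_{kl}\xi_{ik}\xi_{jl}=-\tr(b\xi b\xi)$. We obtain
\begin{equation}\label{eq:matsushima}
\E_m\tr(b\xi b\xi)=\sum_{k,l}b_{kl}\,M(m_k,[Z_b,X_l]m;m).
\end{equation}

First sum \eqref{eq:matsushima} over the orthonormal basis $b=E_{pq}-E_{qp}$, $p<q$, of $\mathfrak{so}(\fp)$. On the left we use
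\begin{equation}\label{eq:trace}
\sum_b\tr(b\xi b\xi)=\tr\xi^2-(\tr\xi)^2 .
\end{equation}
On the right $Z_b=[X_p,X_q]$, so we get $\sum_{p,q}M(m_p,((\ad X_q)^2X_p)m;m)$. The symmetric operator $\sum_q(\ad X_q)^2$ equals $\frac12$ on $\fp$, because its quadratic form at $X$ is $\tr((\ad X)^2|_\fp)=\frac12B(X,X)$. Hence
\begin{equation}\label{eq:bochner}
\E_m\tr\xi^2=L+\tfrac12\En(m).
\end{equation}

Next sum \eqref{eq:matsushima} over an orthonormal basis of $\fh^\perp\subset\mathfrak{so}(\fp)$. For $b\in\fh^\perp$ and $W\in\fk$,
\[
B(Z_b,W)=-\tfrac12\sum_{i,j} b_{ij}B(X_i,[W,X_j])=0,
\]
so $Z_b=0$ and the right side vanishes. The identity \eqref{eq:trace} holds for every orthonormal basis of $\mathfrak{so}(\fp)$. Together with Lemma~\ref{lem:theta}, it gives
\[
0=\E_m\Big(\tr\xi^2-(\tr\xi)^2-\sum_r\tr(A_r\xi A_r\xi)\Big)\ge(1-\theta)\,\E_m\tr\xi^2-L .
\]
Substituting \eqref{eq:bochner} completes the proof.
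\end{proof}

\subsubsection*{Construction of the labels.}
Fix a real bi-$K$-invariant function $\varphi\in C_c^\infty(G)$ such that $f=\varphi^2$ is a probability density. On left $K$-invariant functions, $\Delta$ is the Laplacian of the symmetric space $K\backslash G$. Let $p_t$ be its heat kernel, viewed as a positive bi-$K$-invariant probability density on $G$. Then $f*p_t=p_t*f$ solves the heat equation with initial value $f$. For $\eps>0$ put
\[
r=\eps\int_0^\infty e^{-\eps t}p_t\,dt,\qquad m=f*r ,
\]
suppressing $\eps$ from the notation. Then $m$ is a positive, left $K$-invariant probability density. It is a smooth vector, with $Xm=(Xf)*r$. Integration by parts in $t$ gives
\begin{equation}\label{eq:resolvent}
\Delta m=\eps(m-f).
\end{equation}
In particular $|F_{\Delta m}|=\eps|F_m-F_f|\le\eps$, so Proposition~\ref{prop:poincare} yields
\begin{equation}\label{eq:energy}
\En(m)\le\frac{2\theta}{1-\theta}\,\eps^2 .
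\end{equation}

\begin{lemma}\label{lem:approx}
As $\eps\to0$, the following hold.
\begin{enumerate}
\item If $z$ has density $f$ and is independent of $\omega$, then the law of $F_m(z)$ converges to Lebesgue measure on $[0,1]$.
\item $N(am-m)\to0$ for every $a\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $k\ge1$, and write $m^{(j)}$ for $j$ arguments equal to $m$. Apply \eqref{eq:leibniz} to $M(m^{(k)};m_i)$ with $X=X_i$, and then apply \eqref{eq:sum} to $m_i,m_i,m^{(k-1)}$. This gives
\[
M(m^{(k)};\Delta m)=-k\sum_iM(m_i,m^{(k-1)};m_i)=\binom k2\sum_iM(m_i,m_i,m^{(k-2)};m),
\]
where the right side is $0$ for $k=1$. Since $0\le F_m\le1$, the right side lies between $0$ and $\binom k2\En(m)$. By \eqref{eq:sum} we have $M(m^{(k)};m)=\frac1{k+1}$. So \eqref{eq:resolvent} gives
\[
0\le\frac1{k+1}-\E F_m(z)^k\le\binom k2\frac{\En(m)}{\eps}.
\]
By \eqref{eq:energy}, all moments converge to those of Lebesgue measure.

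(2) Since $m_i=(2\varphi X_i\varphi)*r$, the Cauchy--Schwarz inequality gives $m_i^2\le4m\cdot((X_i\varphi)^2*r)$. Hence $\int m_i^2/m\le C$, with $C$ independent of $\eps$. By \eqref{eq:power} and Cauchy--Schwarz again,
\[
\sup|F_{m_i}|^4\le\Big(2\int|F_{m_i}|\,|m_i|\Big)^2\le4C\int F_{m_i}^2\,m .
\]
Therefore $N(m_i)^4\le4C\,\En(m)\to0$, and so $N(Xm)\to0$ for every $X\in\fp$. Write $a=\exp(X)k$ with $X\in\fp$ and $k\in K$. In $L^1(G)$ we have
\[
am-m=\int_0^1\exp(tX)\,Xm\,dt .
\]
As $N$ is a continuous invariant seminorm, $N(am-m)\le N(Xm)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
For $x\in G$ define
\[
U(x)=\int_G1_{\{xy\prec x\}}\,m(y)\,dy\in[0,1].
\]
This depends $\Gamma$-equivariantly on $\prec$. For $\omega=(\prec,g)$ and $a\in G$ we have $U(ga)=F_{am}(a)$.

Let $(d_\gamma)_{\gamma\in\Gamma}$ be independent uniform points of $D$, independent of $\prec$, and set $u(\gamma)=U(\gamma d_\gamma)$. The law $\eta_\eps$ of $(\prec,u)$ is a factor of the product of $\mu$ with a Bernoulli shift. A Bernoulli shift of an infinite group is weakly mixing, so $\eta_\eps$ is ergodic. We verify the two conditions of Lemma~\ref{lem:limit} as $\eps\to0$.

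The variable $u(e)$ has the law of $F_m(e)$. By $G$-invariance this is also the law of $F_{zm}(z)$, for $z$ as in Lemma~\ref{lem:approx}(1). By Lemma~\ref{lem:approx}(2) and bounded convergence,
\[
\E|F_{zm}(z)-F_m(z)|\le\int N(zm-m)f(z)\,dz\to0 .
\]
So condition (a) follows from Lemma~\ref{lem:approx}(1).

For (b), fix $\gamma\ne e$. For $g\in D$ and $a\in G$ let
\[
\psi(g,a)=\int\big(U(g)-U(ga)\big)^+\,1_{\{g\prec ga\}}\,d\mu(\prec)\in[0,1].
\]
If $g\prec ga$, then $e<_\omega a$, so
\[
U(g)-U(ga)=F_m(e)-F_{am}(a)\le F_m(a)-F_{am}(a).
\]
Hence $\int_D\psi(g,a)\,dg\le N(am-m)$. Substituting $d_e=g$ and $\gamma d_\gamma=ga$, we see that the integral in (b) equals
\[
\int_G\int_D1_{\gamma D}(ga)\,\psi(g,a)\,dg\,da\le\int_G\min\big\{N(am-m),\ \vol(D\cap\gamma Da^{-1})\big\}\,da .
\]
Since $\int_G\vol(D\cap\gamma Da^{-1})\,da=1$, the right side tends to $0$ by dominated convergence. Lemma~\ref{lem:limit} now provides the rank function.
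\end{proof}

\section{Groups satisfying the spectral criterion}\label{sec:complexes}

Let $Y$ be a connected, locally finite, $2$-dimensional simplicial complex in which every edge lies in a triangle. Assume that all vertex links are connected, and that the first nonzero eigenvalues of their normalized Laplacians are at least $\lambda>\frac12$. Let $\Gamma$ be an infinite group acting simplicially on $Y$, with finite vertex stabilizers and finitely many orbits of simplices. Then $\Gamma$ has property (T) \cite{BS,Pan,Zuk}; see also \cite[Section 5.5]{BHV}.

\begin{thm}\label{thm:complex}
Every ergodic IRO on $\Gamma$ has a rank function. Consequently, both conclusions of Theorem~\ref{thm:main} hold for $\Gamma$, and every action of $\Gamma$ on $\R$ by increasing homeomorphisms is trivial.
\end{thm}

This applies to cocompact lattices of all locally finite thick $\widetilde A_2$-buildings, including the exotic ones. For a building of order $q\ge2$ one has $\lambda=1-\sqrt q/(q+1)>\frac12$.

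We return to the lexicographic order on $\Omega$. For a fixed ergodic IRO, write $[h_1,h_2;h_3]=\E\int F_{h_1}F_{h_2}h_3$. The following identity takes the place of Lemma~\ref{lem:cancel}.

\begin{lemma}\label{lem:triangle}
If $p,q,r\in L^1(\Omega)$ have integral zero and $p+q+r=0$, then
\[
[p,p;r]+[q,q;p]+[r,r;q]=0 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:sum}, $[p,p;p]=[q,q;q]=0$ and $2[p,q;q]=-[q,q;p]$. Substituting $r=-p-q$ gives $[p,p;r]=-[p,p;q]$ and $[r,r;q]=[p,p;q]-[q,q;p]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
For a $\Gamma$-invariant function of ordered triangles $(x,y,z)$, let $\Av$ denote its average over the orbits, each weighted in inverse proportion to the order of its stabilizer. This average is unchanged by permuting $x,y,z$. By the orbit--stabilizer formula it can be computed in two steps. First choose $x$ among representatives $x_1,\dots,x_n$ of the vertex orbits, with suitable positive probabilities. Then choose a uniform ordered edge $(y,z)$ in the link of $x$.

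For a function $\phi$ on the vertices, let $R\phi(x)$ be the mean of $\phi(y)$ in the second step, and let $\Delta=R-1$. The spectral assumption says that the mean of $(\phi(y)-\phi(z))^2$ is at least $2\lambda$ times the variance of $\phi(y)$. That is,
\begin{equation}\label{eq:link}
\operatorname{mean}\,(\phi(y)-\phi(z))^2\ge2\lambda\Big(\operatorname{mean}\,(\phi(y)-\phi(x))^2-(\Delta\phi(x))^2\Big).
\end{equation}

Let $f_{\gamma x_j}$ be the uniform probability density on $\gamma\Gamma_{x_j}\times[0,1]$, where $\Gamma_{x_j}$ is the stabilizer of $x_j$. For $\eps>0$ put
\[
m_x=\sum_{k\ge0}\eps(1+\eps)^{-k-1}(R^kf)_x .
\]
This is an equivariant family of probability densities on $\Omega$, and $(\Delta m)_x=\eps(m_x-f_x)$. Write $F_x=F_{m_x}$, and let
\[
\En=\Av[m_y-m_x,m_y-m_x;m_x].
\]

\emph{The energy bound.} Apply Lemma~\ref{lem:triangle} to $p=m_y-m_z$, $q=m_z-m_x$ and $r=m_x-m_y$. Its three terms are cyclic permutations of one another, so $\Av[p,p;r]=0$. Hence $\Av[p,p;m_x]=\Av[p,p;m_y]=\En$.

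Now apply \eqref{eq:link} to $\phi(v)=F_v(w)$, for which $|\Delta\phi|\le\eps$. Integrate against $m_x(w)\,dw$, take expectations, and average over $x$. We get $\En\ge2\lambda(\En-\eps^2)$, so
\[
\En\le\frac{2\lambda}{2\lambda-1}\,\eps^2 .
\]

\emph{Neighboring distribution functions.} Let $x,y$ be adjacent and let $h=m_y-m_x$. By \eqref{eq:sum}, $\int F_h^2h=0$, so $\int F_h^2m_x=\int F_h^2m_y$. Then \eqref{eq:power} gives $\sup|F_h|^3\le6\int F_h^2m_x$, whose expectation is $O(\En)$. Since $Y$ is connected,
\begin{equation}\label{eq:close}
\E\sup|F_v-F_{v'}|\to0\quad\text{as }\eps\to0,\text{ for all vertices }v,v'.
\end{equation}

\emph{Moments.} By the equation for $\Delta m$ and the symmetry between $x$ and $y$,
\[
\eps\Big(\frac1{k+1}-\Av\E\int F_x^kf_x\Big)=\Av\E\int F_x^k\,h=-\frac12\sum_{j=0}^{k-1}\Av\E\int F_hF_x^jF_y^{k-1-j}\,h .
\]
Apply \eqref{eq:sum} to two copies of $h$, $j$ copies of $m_x$, and $k-1-j$ copies of $m_y$. It shows that each integral in the last sum has absolute value at most $\frac{k-1}2\int F_h^2m_x$. The right side is therefore $O(\eps^2)$, and $\Av\E\int F_x^kf_x\to\frac1{k+1}$.

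\emph{The labels.} Let $(t_\gamma)$ be independent uniform points of $[0,1]$, independent of $\prec$, and put $u(\gamma)=F_{\gamma x_1}(\gamma,t_\gamma)$. As before, the law of $(\prec,u)$ is invariant and ergodic. Invariance under $\Gamma_{x_j}$ and \eqref{eq:close} give
\[
\E\int F_{x_j}^kf_{x_j}=\E F_{x_j}(e,t_e)^k=\E u(e)^k+o(1)
\]
for each $j$. So the moments of $u(e)$ converge to those of Lebesgue measure, which is condition (a) of Lemma~\ref{lem:limit}. If $e\prec\gamma$, then
\[
u(e)\le F_{x_1}(\gamma,t_\gamma)\le u(\gamma)+\sup|F_{x_1}-F_{\gamma x_1}| ,
\]
so \eqref{eq:close} gives condition (b). Thus the IRO has a rank function. The remaining assertions follow from Propositions~\ref{prop:obstruction} and~\ref{prop:line}.
\end{proof}

\section{Further discussion and open questions}

\subsection{General Kazhdan groups}
Both proofs use a specific local formula that implies property (T). We do not know how to derive the energy bound from property (T) alone.

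\begin{quest}
Does every ergodic IRO on every countably infinite Kazhdan group have a rank function?
\end{quest}

By Proposition~\ref{prop:obstruction}, a positive answer would show that no nontrivial countable Kazhdan group is left-orderable.

\subsection{Lattices in products}
When $\fg$ has an ideal $\mathfrak{so}(n,1)$ or $\mathfrak{su}(n,1)$, Lemma~\ref{lem:ranktwo} fails, and Proposition~\ref{prop:poincare} is no longer available. The theorem of \cite{DH} suggests that irreducibility might compensate for this.

\begin{quest}
Can an irreducible lattice in $\SL_2(\R)\times\SL_2(\R)$ have an extendable cone that generates it?
\end{quest}

\end{document}
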